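\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\rv}{\operatorname{rv}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
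\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\title[Rotation sets in dimension three and higher]{Geometry and entropy of rotation sets of smooth maps in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $d\geq 3$ every convex body in $\bR^d$ is the rotation set of a volume preserving $C^\infty$ diffeomorphism of $\bT^d$. The diffeomorphism has zero topological entropy, and each point of the body is the rotation vector of an ergodic measure. The same holds for every compact convex set that has dimension at least three or contains a rational point. Next, for $d\geq5$, we determine the entropy functions of $C^\infty$ diffeomorphisms on a given convex body: they are exactly the non-negative concave upper semi-continuous functions. Finally, for $d\geq4$, every compact set that is star-shaped about a rational point is the Misiurewicz--Ziemian rotation set of such a diffeomorphism. The construction also applies to asymptotic cycles of flows on any closed oriented manifold of dimension at least three.
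\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $f$ be a homeomorphism of $\bT^d=\bR^d/\bZ^d$ isotopic to the identity, and let $F$ be a lift of $f$. The displacement $\Phi=F-\id$ is a continuous potential on $\bT^d$. Each invariant probability measure $\mu$ has a \emph{rotation vector} $\rv(\mu)=\int\Phi\,d\mu$, and these vectors form the compact convex \emph{rotation set} $\Rot(F)$. The \emph{entropy function}
\[
H(w)=\sup\{h_\mu(f):\ \rv(\mu)=w\},\qquad w\in\Rot(F),
\]
measures how much of the dynamics travels with velocity $w$. Two smaller sets are also in use. The set $\Rot_E(F)$ consists of the rotation vectors of ergodic measures. The \emph{pointwise rotation set} $\Rot_{Pt}(F)$ of Misiurewicz and Ziemian \cite{MZ} consists of all limits of $(F^{n_j}(x_j)-x_j)/n_j$ with $n_j\to\infty$. One has
\begin{equation}\label{incl}
\Rot_E\subset\Rot_{Pt}\subset\Rot.
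\end{equation}
The realization problem asks which sets, and which functions on them, occur in this way.

For $d=1$ the rotation set is a point. For $d=2$, Kwapisz realized all rational polygons \cite{Kw1} and a set that is not a polygon \cite{Kw2}. Further examples with countably many extreme points are due to Boyland, de Carvalho and Hall \cite{BCH}. Planar topology also imposes restrictions. Non-empty interior forces positive entropy \cite{Fr,LM}, and by a theorem of Le Calvez and Tal \cite{LT} the boundary cannot contain a segment of irrational slope with a rational point in its interior. Much less is known for $d\geq3$. Polytopes can be produced by flowing along disjoint tubes, and $\Rot_{Pt}$ need not be convex. Bonomo, Lima and Varandas \cite{BLV} showed that a generic volume preserving homeomorphism has a rational polytope as its rotation set.

Kucherenko and Wolf \cite{KW} studied the version of the problem in which the map is a shift and the potential may be chosen freely. They proved that every compact convex set is the rotation set of a continuous potential. Building on work of Jenkinson \cite{Je}, they also proved that for H\"older potentials $H$ is real-analytic and positive in the interior. Flexibility of pressure and entropy functions for continuous potentials was later established in \cite{KQ,HLT}. These constructions do not carry over to the torus. There the potential is dictated by the map and is as smooth as the map. On a horseshoe it is cohomologous to a locally constant potential, and such potentials give only polytopes \cite{Z}.

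In this paper we show that from dimension three on, smooth conservative torus maps nevertheless realize every convex body.

\subsection{Statement of the results}
All diffeomorphisms below are of class $C^\infty$ and isotopic to the identity. A \emph{convex body} is a compact convex set with non-empty interior. Our first result is the following (see Theorem \ref{thmtorus} in the text).

\begin{thmA}
Let $d\geq3$, and let $K\subset\bR^d$ be a compact convex set that has dimension at least three or contains a point of $\bQ^d$. Then there is a volume preserving diffeomorphism of $\bT^d$ with zero topological entropy and with a lift $F$ such that
\[
\Rot_E(F)=\Rot_{Pt}(F)=\Rot(F)=K.
\]
\end{thmA}

Thus the round ball is the rotation set of a smooth map of $\bT^3$, and so is a convex body with a dense set of corners or an arbitrary irrational polytope. By \cite{LT}, the bound $d\geq3$ is sharp even for convex bodies and homeomorphisms.

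Next, we turn to the entropy function. It is always concave, and for $C^\infty$ maps it is upper semi-continuous by a theorem of Newhouse \cite{N}. In dimension five and higher there is no other restriction.

\begin{thmB}
Let $d\geq5$, let $K\subset\bR^d$ be a convex body, and let $H:K\to[0,\infty)$. There is a diffeomorphism of $\bT^d$ with rotation set $K$ and entropy function $H$ if and only if $H$ is concave and upper semi-continuous. In that case the diffeomorphism can be chosen volume preserving, and such that every $w\in K$ is the rotation vector of an ergodic measure of entropy $H(w)$.
\end{thmB}

In contrast with the analyticity theorem of \cite{KW}, the entropy function of a smooth map can therefore fail to be differentiable on a dense subset of $\inte K$. It can also be discontinuous on $\partial K$, a phenomenon found for shifts by Wolf \cite{Wo}.

Our last result concerns rotation sets that are not convex (see Theorem \ref{thmstar}).

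\begin{thmC}
Let $d\geq4$, and let $K\subset\bR^d$ be compact and star-shaped about a point of $\bQ^d$. Then there is a volume preserving diffeomorphism of $\bT^d$ with zero topological entropy and with a lift $F$ such that $\Rot_E(F)=\Rot_{Pt}(F)=K$.
\end{thmC}

Theorems A and B follow from a result about flows on arbitrary closed oriented manifolds, Theorem \ref{thmmain}. Three questions are left open: segments and two-dimensional convex sets without rational points, the entropy functions for $d=3,4$, and the pointwise rotation sets not covered by Theorems A and C.

The proofs use the approximation by conjugation method of Anosov and Katok \cite{AK}, in the Baire category form of Fathi and Herman \cite{FH}; see also \cite{FK}. A conjugate of a translation has a single rotation vector, so we do not apply the method to the torus itself. We apply it to the return map of a contractible cross-section. After leaving the section, the flow splits into streams that run through different handles and then merge again. Between the streams the flow stagnates. This makes the splitting smooth, and it slows down the orbits that come close to a dividing line. The homology gained in one return is then a fixed piecewise constant function on the section, and the return time is unbounded but integrable. Roof functions of this kind are familiar from conservative flows on surfaces \cite{Ko}. It remains to prescribe the statistics of \emph{all} orbits of the return map, and for this conjugation is flexible enough.

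Section 2 collects background material. In Section 3 we build the flow with stagnation, and in Section 4 we prescribe its rotation set. Section 5 adds entropy and contains the proofs of Theorems A and B. Theorem C is proved in Section 6.

\section{Preliminaries}

\subsection{Rotation sets of maps and flows}\label{secrot}
The sets $\Rot$, $\Rot_E$, $\Rot_{Pt}$ and the function $H$ are defined in the same way for any continuous map of a compact metric space and any continuous potential with values in $\bR^m$, with Birkhoff averages in place of average displacements. The inclusions \eqref{incl} remain valid \cite{KW}. By ergodic decomposition, every extreme point of $\Rot$ belongs to $\Rot_E$. The three sets do not change if we add a continuous coboundary to the potential. Nor do they change if we pull the potential back to a topological extension, since every ergodic measure has an ergodic lift.

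Let $X$ be a smooth vector field with flow $X^t$, considered on a compact invariant set, and let $\phi$ be a continuous $\bR^m$-valued function. By the rotation sets of the pair $(X,\phi)$ we mean those of the map $X^1$ and the potential $\int_0^1\phi\circ X^t\,dt$. Averaging $X^1$-invariant measures over time gives
\[
\Rot(X,\phi)=\Big\{\int\phi\,d\mu:\ \mu\text{ an invariant probability measure of the flow}\Big\}.
\]
In particular $\Rot(cX,c\phi)=c\Rot(X,\phi)$ for $c\geq0$. Adding to $\phi$ the derivative of a smooth function along $X$ changes the potential by a coboundary.

On a closed manifold $M$ we fix a closed $1$-form $\eta$ with values in $H_1(M;\bR)$ whose integral over each loop is the class of that loop. On a torus we take $\eta=dx$. Then $\Rot(X,\eta(X))$ is the set of asymptotic cycles of $X$ in the sense of Schwartzman \cite{Sc}.

\subsection{Entropy}\label{secent}
We use three classical theorems.
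\begin{enumerate}
\item (Abramov \cite{Ab}.) The suspension of an invertible measure preserving system $(g,\mu)$ under an integrable roof $\tau$ has entropy $h_\mu(g)/\int\tau\,d\mu$.
\item (Newhouse \cite{N}.) For a $C^\infty$ map of a closed manifold, $\mu\mapsto h_\mu$ is upper semi-continuous.
\item (Ledrappier and Walters \cite{LW}.) Let $\pi:(Y',f')\to(Y,f)$ be a factor map of compact metric systems, and let $\mu$ be $f$-invariant. Then
\begin{equation}\label{LW}
\sup_{\pi_*\mu'=\mu}h_{\mu'}(f')=h_\mu(f)+\int h(f',\pi^{-1}y)\,d\mu(y),
\end{equation}
where $h(f',\pi^{-1}y)$ is Bowen's topological entropy of the fiber.
\end{enumerate}

\subsection{Quarter turns}
The following maps are a standard tool in conjugation constructions; see \cite{FS}.

\begin{lemma}\label{lemturn}
For $0<\sigma<1/4$ there is an area preserving diffeomorphism $R_\sigma$ of $[0,1]^2$ that is the identity outside $[\sigma,1-\sigma]^2$ and equals $(s,r)\mapsto(r,1-s)$ on $[2\sigma,1-2\sigma]^2$.
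\end{lemma}

\begin{proof}
Take a smooth convex curve that lies strictly between the two squares and is invariant under the quarter turn. Let $E$ be the square of its gauge function with respect to the center. By homogeneity, all orbits of the Hamiltonian flow of $E$ away from the center have the same period. By symmetry, the flow over a quarter period, in the appropriate direction, is the quarter turn. Replace $E$ by $\varphi(E)$, where $\varphi'=1$ on $[0,1]$ and $\varphi'=0$ on $[1+\delta,\infty)$ with $\delta$ small. The corresponding map is rigid inside the curve, hence smooth at the center, and it has the required properties.
\end{proof}

\section{A flow with stagnation}

\subsection{The vector field}
Let $S=\bR^2\times(\bR/8\bZ)$, with coordinates $(x,y,t)$ and Lebesgue volume. Let $n$ be a large integer, to be fixed in Section \ref{seclabel}. Cut $Q=(0,1)^2$ into $n^2$ open squares of side $1/n$. We call them \emph{cells} and denote their union by $Q^\circ$.

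Choose smooth non-decreasing functions $k_{\rm in},k_{\rm out}:\bR\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, such that
\begin{itemize}
\item $k_{\rm in}'>0$ on $(0,1)$, and $k_{\rm in}(x)=x$ on $[\frac1{10},\frac9{10}]$;
\item $\{k_{\rm out}'>0\}$ is the union of open intervals $J_1,\dots,J_n$ with disjoint closures, and $k_{\rm out}(J_i)=(\frac{i-1}n,\frac in)$.
\end{itemize}
Let $\lambda:\bR/8\bZ\to[0,1]$ be smooth, with $\lambda=0$ on $[-1,1]$, $\lambda<1$ on $(-2,2)$, and $\lambda=1$ on $[2,6]$. Put $k_t=(1-\lambda(t))k_{\rm in}+\lambda(t)k_{\rm out}$ and define
\[
u=(u_1,u_2)=(k_t(x),k_t(y)),\qquad X_0=\nabla u_1\times\nabla u_2,\qquad \rho=k_t'(x)k_t'(y).
\]
The field $X_0$ is smooth and divergence free, and it has compact support $\Sigma$. The function $u$ is a first integral, and $dt(X_0)=\rho\geq0$.

The field vanishes exactly where $\rho$ does. Indeed, if $|t|<2$ and $\rho=0$, then $x$ or $y$ lies outside $(0,1)$, so one of the two gradients is zero. If $t\in[2,6]$, then $X_0$ is the vertical field of speed $\rho$.

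On the set $\{\rho>0\}$ the pair $(u,t)$ is a system of coordinates, with range
\[
\big(Q\times(-2,2)\big)\cup\big(Q^\circ\times\bR/8\bZ\big).
\]
In these coordinates $X_0=\rho\,\partial_t$, and the volume is $\rho^{-1}du\,dt$. Hence each $u\in Q^\circ$ corresponds to a closed orbit of period
\[
\tau(u)=\int_{\bR/8\bZ}\frac{dt}{\rho(u,t)},
\]
while the orbits with $u\in Q\setminus Q^\circ$ never leave $\{|t|<2\}$. We put $\tau=\infty$ on $Q\setminus Q^\circ$. The function $\tau$ is continuous on $Q^\circ$ and bounded below by a positive constant. It tends to infinity at the boundaries of the cells, because $\rho(u,t)\to0$ there for $t\in[2,6]$. Thus
\begin{equation}\label{tau}
\tau\text{ is lower semi-continuous on }Q,\qquad \int_Q\tau\,du\leq\operatorname{vol}\Sigma<\infty.
\end{equation}

For each cell $C=k_{\rm out}(J_i)\times k_{\rm out}(J_j)$ choose an open rectangle $\Pi_C\supset\overline{J_i\times J_j}$, in such a way that the closures of these rectangles are disjoint and lie in $(-1,2)^2$. Then $\Sigma$ is contained in the open set
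\[
W=\big((-1,2)^2\times(-3,3)\big)\cup\bigcup_C\big(\Pi_C\times\bR/8\bZ\big).
\]
This is a box with one handle $\Pi_C\times[3,5]$ for each cell.

\subsection{Labels and rotation vectors}\label{seclabel}
Let $o$ be the center of $Q$, and put
\[
B=\{|u-o|\leq\tfrac38\},\qquad A=\{\tfrac16\leq|u-o|\leq\tfrac13\}.
\]
On the annulus $A$ we use coordinates $(\theta,r)\in\bR/\bZ\times[0,1]$, where $2\pi\theta$ is the polar angle and the \emph{height} $r$ is an affine function of $|u-o|^2$. The normalized area on $A$ is $d\theta\,dr$. Fix a radial Hamiltonian supported in $B$ whose flow $T^\alpha$ is $(\theta,r)\mapsto(\theta+\alpha,r)$ on $A$.

Let $m\geq1$, and let $e_1,\dots,e_m$ be a basis of $\bR^m$. Fix $n$ so large that there are $2m$ cells whose closures lie in $\inte A$ and have pairwise disjoint ranges of heights. Give these cells the \emph{labels} $\pm e_1,\dots,\pm e_m$, and give all other cells the label $0$. Define $a:Q\to\bR^m$ to be the label on each cell and $0$ on $Q\setminus Q^\circ$. Then
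\begin{equation}\label{mean}
\int_Aa\,du=0,\qquad a=0\ \text{ outside }\inte A.
\end{equation}
Let $\beta(t)$ be a smooth function of integral one supported in $(3,5)$. Define a closed $\bR^m$-valued $1$-form $\omega$ on $W$ by $\omega=a(C)\beta(t)\,dt$ on the handle of the cell $C$, and by $\omega=0$ on the box. For a probability measure $\mu$ on $Q$ we put
\[
v(\mu)=\frac{\int a\,d\mu}{\int\tau\,d\mu},
\]
with $v(\mu)=0$ if the denominator is infinite.

We now insert a return map. On $B\times[-1,1]$ we have $u=(x,y)$ and $X_0=\partial_t$. Let $\cP$ be the Fr\'echet space of smooth functions on $S$ supported in $B\times[-\frac12,\frac12]$. For $G\in\cP$ put
\[
X_G=X_0+(\partial_yG)\,\partial_x-(\partial_xG)\,\partial_y .
\]
This field is divergence free and has the same zeros as $X_0$. We have $dt(X_G)=\rho$, so the function $\omega(X_G)=\omega(X_0)$ does not depend on $G$. Let $g_G$ be the map generated by the time dependent Hamiltonian $G$ from $t=-1$ to $t=1$. It is an area preserving diffeomorphism of $Q$ supported in $B$. We abbreviate $\Rot(G)=\Rot(X_G,\omega(X_0))$, taking $\Sigma$ as the phase space.

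\begin{lemma}\label{lemsusp}
The set $\Rot(G)$ contains $v(\mu)$ for every $g_G$-invariant probability measure $\mu$. The rotation vector of an ergodic measure of the flow is either $0$ or $v(\mu)$ for some ergodic $\mu$. If $g_G$ has zero topological entropy, then so does the flow.
\end{lemma}

\begin{proof}
An orbit that starts at $(u,1)$ with $u\in Q^\circ$ runs through the handle of the cell containing $u$. It returns to the section $\{t=1\}$ at $g_G(u)$ after time $\tau(u)$, and the integral of $\omega$ along the way is $a(u)$. So if $\int\tau\,d\mu<\infty$, the normalized suspension of $\mu$ is an invariant probability measure with rotation vector $v(\mu)$. The vector $0$ is realized by rest points.

Conversely, consider an ergodic measure of the flow that is not carried by a rest point. The integral of $\rho$ is positive, so the lifted coordinate $t$ is unbounded in both time directions along almost every orbit. Almost every orbit therefore crosses $\{t=1\}$ infinitely often, always in $Q^\circ$. Hence the measure is the suspension of an ergodic $\mu$ with $\int\tau\,d\mu<\infty$. The last claim follows from Abramov's formula and the variational principle.
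\end{proof}

We will change the return map by the following device. Let $E$ be a Hamiltonian supported in $B$, with flow $\psi^s$. Let $\beta_0$ be a smooth function of integral one supported in $(-\frac12,\frac12)$, and put $\beta_1(t)=\int_{-1}^t\beta_0$. The composition formula for Hamiltonian isotopies shows that
\begin{equation}\label{pert}
G^s(u,t)=s\beta_0(t)E(u)+G\big(\psi^{-s\beta_1(t)}u,t\big)
\quad\text{satisfies}\quad g_{G^s}=\psi^s\circ g_G .
\end{equation}
Moreover, $G^s\to G$ in $\cP$ as $s\to0$. If $E$ and $G$ depend smoothly on a parameter in $[0,1]$, the convergence holds in the $C^\infty$ topology of families.

\subsection{Embedding in a manifold}
Let $B^{d-3}$ be the open unit ball of $\bR^{d-3}$, which is a point if $d=3$. The loops $\{\text{point of }\Pi_C\}\times\bR/8\bZ$ form a basis of the first homology of $W$.

\begin{lemma}\label{lememb}
Let $M$ be a closed connected oriented manifold of dimension $d\geq3$ with a volume form $\Omega$, and assign a class in $H_1(M;\bZ)$ to each cell. Then there is a smooth embedding $\iota:W\times B^{d-3}\to M$ that takes the loop of each cell to the assigned class, and such that $\iota^*\Omega$ is a constant multiple of Lebesgue volume.
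\end{lemma}

\begin{proof}
The closure of $W\times B^{d-3}$ is a $d$-ball with orientable $1$-handles. Embed the ball in a chart. Join the two feet of each handle by an arc outside the ball that represents the assigned class. Since $d\geq3$, such arcs exist and can be taken embedded and disjoint. Since $M$ is oriented, tubular neighborhoods of the arcs can be matched with the feet at both ends. This gives an embedding of the closed handlebody.

For small $c>0$, the push-forward of $c$ times Lebesgue volume extends to a volume form on $M$ with the same total volume as $\Omega$. By Moser's theorem \cite{Mo}, a diffeomorphism isotopic to the identity carries this form to $\Omega$. We compose the embedding with it.
\end{proof}

\section{The geometry of rotation sets}

In this section we show that the flows $X_G$ realize all convex sets containing the origin. For use in Section 6 we include a parameter $z\in[0,1]$. Theorems A and B need only a single value of $z$.

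Throughout the section, $\cK\subset[0,1]\times\bR^m$ is a compact set whose slices $K_z=\{w:(z,w)\in\cK\}$ are convex and contain $0$.

\begin{theorem}\label{thmcore}
There are $c>0$ and a smooth family $(G_z)_{z\in[0,1]}$ in $\cP$ such that, for every $z$, the flow of $X_z=cX_{G_z}$ has zero topological entropy and
\[
\Rot(X_z,\omega(X_z))=K_z.
\]
\end{theorem}

Call $\cN\subset[0,1]\times\bR^m$ an \emph{admissible neighborhood} if it is open, contains $\cK$, and has convex slices $N_z$. We give spaces of probability measures the weak$*$ topology. The function $v$ is not continuous in this topology, but its discontinuities only move vectors towards the origin.

\begin{lemma}\label{lemopen}
Let $\cN$ be an admissible neighborhood. Then the set
\[
\cU=\{(z,\mu)\in[0,1]\times\Prob(A):\ v(\mu)\in N_z\}
\]
is open and has convex slices.
\end{lemma}

\begin{proof}
The value of $v$ at a convex combination of $\mu$ and $\mu'$ lies in the convex hull of $0$, $v(\mu)$ and $v(\mu')$. This gives convexity.

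Let $(z_i,\mu_i)\to(z,\mu)\in\cU$. By \eqref{tau} we have $\liminf\int\tau\,d\mu_i\geq\int\tau\,d\mu$. If the right side is infinite, then $v(\mu_i)\to0$. If it is finite, then $\mu$ gives no mass to the discontinuities of $a$, so $\int a\,d\mu_i\to\int a\,d\mu$. In both cases the bounded sequence $v(\mu_i)$ accumulates only on the segment $[0,v(\mu)]\subset N_z$. Since $\cN$ is open, $(z_i,\mu_i)\in\cU$ for large $i$.
\end{proof}

Let $\cD$ be the group of area preserving diffeomorphisms of $A$ that are the identity near $\partial A$. We extend them to $Q$ by the identity. Families $(\gamma_z)$ in $\cD$ are always smooth in $z$ and equal to the identity on a common neighborhood of $\partial A$. For $\gamma\in\cD$ and $\nu\in\Prob([0,1])$ put
\[
v(\gamma,\nu)=v\big(\gamma_*(d\theta\times\nu)\big).
\]
We identify a probability density $p$ on $[0,1]$ with the measure $p\,dr$, and define
\[
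V(\gamma)=\{v(\gamma,p):\ p\text{ a bounded probability density}\}.
\]
Since $\tau\circ\gamma$ is integrable, all the denominators here are finite, and so $V(\gamma)$ is convex. The measures $\gamma_*(d\theta\times\nu)$ are invariant under $\gamma T^\alpha\gamma^{-1}$ for every $\alpha$. We call a family $(\gamma_z)$ \emph{good} if
\[
K_z\subset\inte V(\gamma_z)\qquad\text{for all }z.
\]

The next proposition is the main step. It brings the rotation vectors of all invariant circles close to $K_z$, while keeping enough of them outside $K_z$ to repeat the procedure.

\begin{proposition}\label{propkey}
Let $(\gamma_z)$ be good, and let $\cN$ be an admissible neighborhood. Then for every sufficiently large $q$ there is a family $(\zeta_z)$ in $\cD$, commuting with $T^{1/q}$, such that the family $\gamma_z'=\gamma_z\zeta_z$ is good and
\begin{equation}\label{allcircles}
v(\gamma_z',\delta_r)\in N_z\qquad\text{for all }z,r\in[0,1].
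\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lemopen}, the set
\[
\cV=\{(z,\nu)\in[0,1]\times\Prob([0,1]):\ v(\gamma_z,\nu)\in N_z\}
\]
is open and has convex slices $\cV_z$. By \eqref{mean}, each slice contains $\delta_0$, $\delta_1$ and $\Leb$. Since the maps $\gamma_z$ preserve area, $z\mapsto(a,\tau)\circ\gamma_z$ is a continuous map into $L^1(A)$. In particular, $v(\gamma_z,p)$ is continuous in $z$ for each bounded density $p$.

\medskip\noindent
\emph{Step 1. Choice of densities.}
Fix $z_0$. The compact set $K_{z_0}$ lies in the open set $N_{z_0}\cap\inte V(\gamma_{z_0})$. So there are finitely many bounded densities $p$ whose vectors $v(\gamma_{z_0},p)$ lie in $N_{z_0}$ and have a convex hull containing $K_{z_0}$ in its interior. By dominated convergence we may take these densities smooth, positive, and equal to $1$ near $0$ and $1$. Both properties of the vectors persist for $z$ near $z_0$, because $\cK$ is compact and $\cN$ is open.

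By compactness of $[0,1]$ we obtain densities $p_1,\dots,p_J$ of this kind, smooth functions $\chi_j:[0,1]\to[0,1]$, and $\varepsilon>0$ such that for all $z$:
\begin{enumerate}
\item[(a)] $p_j\in\cV_z$ whenever $\chi_j(z)>0$;
\item[(b)] $\conv\{v(\gamma_z,p_j):\ \chi_j(z)=1\}$ contains the $\varepsilon$-neighborhood of $K_z$.
\end{enumerate}

\medskip\noindent
\emph{Step 2. A map of the square.}
Choose smooth functions $b_0,\dots,b_J\geq0$ with disjoint compact supports in $(0,1)$. We require $\int b_0=1$ and, for $j\geq1$, that $b_j\leq1$ and $b_j=1$ on an interval $I_j$ of positive length. Define
\[
P_z(s,r)=1+\sum_{j=1}^J\chi_j(z)\Big(b_j(s)-b_0(s)\int b_j\Big)\big(p_j(r)-1\big).
\]
The integral of $P_z$ over each horizontal and each vertical segment of $[0,1]^2$ is $1$, and $P_z=1$ near the boundary of the square.

For $s\in\supp b_j$ with $j\geq1$, the density $P_z(s,\cdot)$ is a convex combination of $1$ and $p_j$, in which $p_j$ appears only if $\chi_j(z)>0$. For all other $s$ it is uniformly close to $1$, provided we keep $b_0$ fixed and take the other supports short. By (a) and the openness of $\cV$, we may therefore assume
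\begin{equation}\label{PinV}
P_z>0,\qquad P_z(s,\cdot)\in\cV_z\quad\text{for all }z,s.
\end{equation}
Moreover, $P_z(s,\cdot)=p_j$ if $s\in I_j$ and $\chi_j(z)=1$.

Following Knothe \cite{Kn}, consider the triangular maps
\[
\Lambda_z(s,r)=\Big(s,\int_0^rP_z(s,r')\,dr'\Big),\qquad
\Lambda_z'(s,r)=\Big(\int_0^sP_z(s',r)\,ds',\,r\Big).
\]
Both are diffeomorphisms of the square with Jacobian $P_z$, and both are the identity near the boundary. Hence $\Psi_z=\Lambda_z'\Lambda_z^{-1}$ preserves area. The map $\Lambda_z^{-1}$ takes Lebesgue measure on $\{s\}\times[0,1]$ to the measure $P_z(s,r)\,dr$ on the same segment, and $\Lambda_z'$ preserves heights. So the $\Psi_z$-image of Lebesgue measure on $\{s\}\times[0,1]$ has height distribution $P_z(s,\cdot)$.

\medskip\noindent
\emph{Step 3. Control of every height.}
Given area preserving diffeomorphisms of the square that are the identity near its boundary, we form their \emph{juxtaposition} as follows. Cut the square into vertical strips of equal width, one for each map, and let each map act on its strip after a horizontal affine rescaling. The result preserves area, and gluing the vertical sides turns it into an element of $\cD$.

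Let $\ell$ be a large integer and $\sigma>0$ a small number, and put $\sigma_i=2^{-i}\sigma$. Let $\zeta_z^0$ be the juxtaposition of the maps $\Psi_zR_{\sigma_i}$, $i=1,\dots,\ell$, where $R_{\sigma_i}$ is given by Lemma \ref{lemturn}. Let $\nu_{z,r}$ be the height distribution of the $\zeta_z^0$-image of Lebesgue measure on $[0,1]\times\{r\}$. It depends continuously on $(z,r)$, and it is the average of the corresponding distributions $\nu_{z,r,i}$ for the maps $\Psi_zR_{\sigma_i}$.

We measure distances in $\Prob([0,1])$ by the $1$-Wasserstein metric. This metric is convex, is bounded by $1$, and induces the weak$*$ topology. Take $\sigma$ so small that each $\Psi_z$ is the identity on the $\sigma$-neighborhood of the boundary, and that each $I_j$ lies in $[\sigma,1-\sigma]$. For given $r$ and $i$ there are three cases.
\begin{itemize}
\item If $r\in[2\sigma_i,1-2\sigma_i]$, then $R_{\sigma_i}$ maps all of the horizontal segment, except for a part of length $4\sigma_i$, isometrically into $\{r\}\times[0,1]$. So $\nu_{z,r,i}$ is within $2\sigma$ of $P_z(r,\cdot)$.
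\item If $r\notin[\sigma_i,1-\sigma_i]$, then the segment is fixed pointwise. So $\nu_{z,r,i}=\delta_r$ is within $\sigma$ of $\delta_0$ or $\delta_1$.
\item Otherwise $\min(r,1-r)\in[\sigma_i,2\sigma_i)$. This happens for at most one $i$.
\end{itemize}
Thus $\nu_{z,r}$ is within $2\sigma+1/\ell$ of a convex combination of $\delta_0$, $\delta_1$ and $P_z(r,\cdot)$. By \eqref{PinV}, the pairs formed by $z$ and such a combination make up a compact subset of $\cV$. Hence, for $\ell$ large and all small $\sigma$,
\begin{equation}\label{nuinV}
\nu_{z,r}\in\cV_z\qquad\text{for all }z,r.
\end{equation}
If $r\in I_j$ and $\chi_j(z)=1$, then the first case holds for every $i$, and so
\begin{equation}\label{nuband}
\nu_{z,r}\text{ is within }2\sigma\text{ of }p_j.
\end{equation}

\medskip\noindent
\emph{Step 4. Passage to large $q$.}
Let $\zeta_z$ be the juxtaposition of $q$ copies of $\zeta_z^0$. It commutes with $T^{1/q}$. The measure $(\zeta_z)_*(d\theta\times\delta_r)$ is invariant under $T^{1/q}$ and has height distribution $\nu_{z,r}$. Therefore
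\begin{equation}\label{limq}
(\zeta_z)_*(d\theta\times\delta_r)\longrightarrow d\theta\times\nu_{z,r}\qquad(q\to\infty),
\end{equation}
uniformly in $z$ and $r$. Indeed, on a continuous test function the two measures differ by at most its oscillation over horizontal arcs of length $1/q$. By \eqref{nuinV}, the pairs $\big(z,(\gamma_z)_*(d\theta\times\nu_{z,r})\big)$ form a compact subset of the open set $\cU$. This proves \eqref{allcircles} for large $q$.

It remains to check goodness. Let $\chi_j(z)=1$, and let $\bar p_j$ be the normalized indicator function of $I_j$. By \eqref{nuband} and \eqref{limq}, the measure $(\zeta_z)_*(d\theta\times\bar p_j)$ is as close as we wish to $d\theta\times p_j$, uniformly in $z$, if $\sigma$ is small and $q$ is large. Since $\zeta_z$ preserves area, the density of this measure is at most $1/|I_j|$. This bound does not depend on $\sigma$ or $q$.

For measures with uniformly bounded densities, weak$*$ convergence implies convergence of the integrals of $L^1$ functions, uniformly on compact subsets of $L^1$. We apply this to the compact family $\{(a,\tau)\circ\gamma_z\}$, and recall that $\tau$ is bounded below. Fixing $\sigma$ small enough, we get for all large $q$
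\[
|v(\gamma_z',\bar p_j)-v(\gamma_z,p_j)|<\varepsilon/2\qquad\text{whenever }\chi_j(z)=1.
\]
By (b) and a comparison of support functions, the convex hull of these vectors $v(\gamma_z',\bar p_j)$ contains $K_z$ in its interior. Since $V(\gamma_z')$ is convex, the family $(\gamma_z')$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcore}]
Let $p$ be the normalized indicator function of the range of heights of the cell labelled $\pm e_i$. Then $v(\id,p)$ is a positive multiple of $\pm e_i$. Hence $V(\id)$ is a neighborhood of $0$. After replacing each $K_z$ by $c^{-1}K_z$ with $c$ large, we may assume that the constant family $\id$ is good. It then suffices to find $(G_z)$ with $\Rot(G_z)=K_z$ and zero entropy.

Call a smooth family $G=(G_z)$ in $\cP$ a \emph{model} if
\[
g_{G_z}=\gamma_zT^\alpha\gamma_z^{-1}\qquad\text{for all }z,
\]
for some good family $(\gamma_z)$ and some $\alpha\in\bR$. The zero family is a model. Let $\cG$ be the closure of the set of models in the $C^\infty$ topology. It is a non-empty completely metrizable space. Put
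\[
\cR(G)=\{(z,w):\ w\in\Rot(G_z)\}.
\]
Weak$*$ limits of invariant measures of converging vector fields are invariant under the limit field, and the function $\omega(X_0)$ is fixed. So the set of triples $(G,z,w)$ with $(z,w)\in\cR(G)$ is closed, and $w$ ranges over a bounded set. Consequently, $\cK\subset\cR(G)$ is a closed condition on $G$, and $\cR(G)\subset\cN$ is an open condition for each open set $\cN$. By Lemma \ref{lemsusp}, every model satisfies $\cK\subset\cR(G)$. Hence so does every $G\in\cG$.

Let $\cN_j$ be the admissible neighborhood whose slice at $z$ is the open $1/j$-neighborhood of
\[
\conv\bigcup_{|z'-z|<1/j}K_{z'}.
\]
Since $\cK$ is compact with convex slices, $\bigcap_j\cN_j=\cK$. Let $\cO_j$ be the set of $G\in\cG$ such that
\[
\cR(G)\subset\cN_j\qquad\text{and}\qquad\sup_z\|Dg_{G_z}^N\|_\infty<e^{N/j}\ \text{ for some }N\geq1.
\]
This set is open. We claim that it is dense.

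Let $G$ be a model with data $(\gamma_z)$ and $\alpha$. For large $q$, let $\gamma_z'=\gamma_z\zeta_z$ be given by Proposition \ref{propkey} for $\cN_j$, and let $l$ be an integer nearest to $q\alpha$. We apply \eqref{pert} to the Hamiltonian flows $\gamma_zT^s\gamma_z^{-1}$. If $q$ is large, this gives a family as close to $G$ as we wish, with return maps
\[
\gamma_zT^{l/q}\gamma_z^{-1}=\gamma_z'T^{l/q}(\gamma_z')^{-1}.
\]
Fix such a $q$. A second application of \eqref{pert}, now to the flows $\gamma_z'T^s(\gamma_z')^{-1}$, replaces $l/q$ by a nearby irrational number $\alpha'$. The resulting family $G'$ is a model, and it is still as close to $G$ as we wish.

The ergodic measures of $g_{G_z'}$ on $A$ are the measures $(\gamma_z')_*(d\theta\times\delta_r)$. All its other ergodic measures have $v=0$, by \eqref{mean}. By \eqref{allcircles} and Lemma \ref{lemsusp}, every ergodic rotation vector of $X_{G_z'}$ lies in the slice of $\cN_j$ at $z$. This slice is convex, and it contains the extreme points of $\Rot(G'_z)$. Hence $\cR(G')\subset\cN_j$. Finally, the derivatives of the iterates of a conjugate of $T^{\alpha'}$ grow at most linearly. So $G'\in\cO_j$, which proves the claim.

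By Baire's theorem there is $G\in\bigcap_j\cO_j$, and it satisfies $\cR(G)=\cK$. By submultiplicativity, $\frac1N\log\|Dg_{G_z}^N\|_\infty\to0$ for each $z$. So $g_{G_z}$ has zero topological entropy, and by Lemma \ref{lemsusp} so does the flow.
\end{proof}

\begin{remark}
The zero family belongs to $\cG$, so $G$ can be taken arbitrarily small. Thus every small enough compact convex set containing $0$ is the rotation set of an arbitrarily $C^\infty$-small conservative perturbation of the single integrable field $X_0$.
\end{remark}

\section{Entropy of rotation sets}

We now place the flow in a manifold. The number $m$ in Theorem \ref{thmcore} is arbitrary, so we can prescribe more averages than there are homology classes. One extra coordinate will force ergodicity, and another will count entropy. The second device relies on skew products driven by an integer valued cocycle, whose entropy was studied by Marcus and Newhouse \cite{MN}.

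\begin{theorem}\label{thmmain}
Let $M$ be a closed connected oriented manifold of dimension $d\geq3$ with a volume form, and let $k\geq0$. Let $K\subset H_1(M;\bR)\times\bR^k$ be compact and convex with $0\in K$. Let $H:K\to[0,\infty)$ be concave and upper semi-continuous, with $H\equiv0$ if $d\leq4$.

Then there are a smooth divergence free vector field $Y$ on $M$ and a smooth function $\Xi:M\to\bR^k$ such that the pair $\big(Y,(\eta(Y),\Xi)\big)$ has rotation set $K$ and entropy function $H$. Moreover, every $w\in K$ is the rotation vector of an ergodic measure of $Y^1$ with entropy $H(w)$.
\end{theorem}

\begin{proof}
Let $D\subset B^{d-3}$ be the closed ball of radius $1/2$, and let $\chi:B^{d-3}\to[0,1]$ be smooth and compactly supported, with $\chi=1$ on $D$. If $d\geq5$, choose a volume preserving isotopy supported in $\inte D$ from the identity to a map $\psi$ of topological entropy $\kappa\in(0,\infty)$. For example, take a planar Hamiltonian isotopy that creates a horseshoe, and cut off the Hamiltonian in the remaining variables. If $d\leq4$, put $\kappa=1$.

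Write $\bR^m=H_1(M;\bR)\times\bR^k\times\bR\times\bR$. Choose its basis to consist of integral classes in the first factor, followed by the standard bases of the other factors. With any Euclidean norm, define
\[
\widehat K=\conv\{(w,|w|^2,s):\ w\in K,\ 0\leq\kappa s\leq H(w)\}.
\]
This set contains $0$. It is compact, because $H$ is upper semi-continuous. By concavity of $H$,
\begin{equation}\label{hypo}
(w,t,s)\in\widehat K\quad\Longrightarrow\quad w\in K,\quad 0\leq\kappa s\leq H(w).
\end{equation}
By strict convexity of $|w|^2$, the point $\widehat w=(w,|w|^2,H(w)/\kappa)$ is an extreme point of $\widehat K$ for every $w\in K$. Theorem \ref{thmcore}, applied to the constant family $\widehat K$, gives a divergence free field $X$ with support $\Sigma$, with zero topological entropy, and with $\Rot(X,\omega(X))=\widehat K$.

\medskip\noindent
\emph{The vector field.}
If $d\geq5$, let $Z_t^\pm$ be smooth time dependent divergence free fields supported in $\inte D$ that vanish for $t$ outside a compact subset of $(3,5)$ and generate $\psi^{\pm1}$. For $\xi\in W$ and $z\in B^{d-3}$, put $Z(\xi,z)=Z_t^\pm(z)$ if $\xi$ lies in the handle labelled $\pm e_m$ and has last coordinate $t$. Put $Z=0$ elsewhere. If $d\leq4$, put $Z=0$. Define
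\[
Y(\xi,z)=\chi(z)X(\xi)+dt(X)(\xi)\,Z(\xi,z).
\]
This field on $W\times B^{d-3}$ is smooth, compactly supported and divergence free, and $\omega(Y)=\chi\,\omega(X)$.

Apply Lemma \ref{lememb}, assigning to each cell the $H_1$-component of its label. We transport $Y$ and $\omega(Y)$ to $M$ and extend them by zero. The form $\iota^*\eta$ has the same periods as the $H_1$-component of $\omega$, so the two differ by an exact form. Since $Y$ has compact support in the handlebody, $\eta(Y)$ differs from the $H_1$-component of $\omega(Y)$ by the derivative along $Y$ of a smooth function on $M$. Let $\Xi$ be the $\bR^k$-component of $\omega(Y)$.

For a $Y^1$-invariant measure $\mu$, let $\widehat{\rv}(\mu)\in\bR^m$ be its rotation vector with respect to $\omega(Y)$, and let $s(\mu)$ be the last coordinate of this vector. The rotation vector $\rv(\mu)$ of the theorem consists of the first two components of $\widehat{\rv}(\mu)$. We use the notation $s(\cdot)$ also for $X^1$-invariant measures on $\Sigma$.

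\medskip\noindent
\emph{The ergodic measures.}
The set $\Sigma\times D$ is invariant, and on it $Y^1$ is a skew product over $X^1$. An ergodic measure $\mu$ that is not carried by $\Sigma\times D$ is carried by a rest point, or by a slice $\Sigma\times\{z\}$ on which $Y=\chi(z)X$. Such a measure has zero entropy, and $\widehat{\rv}(\mu)\in\widehat K$ because $\widehat K$ is convex and contains $0$. A measure on $\Sigma\times D$ has the same vector $\widehat{\rv}$ as its projection to $\Sigma$. By ergodic decomposition,
\begin{equation}\label{inKhat}
\widehat{\rv}(\mu)\in\widehat K\qquad\text{for every invariant }\mu.
\end{equation}

We claim that for every ergodic measure $\nu$ of $X^1$,
\begin{equation}\label{lifts}
\sup\{h_\mu(Y^1):\ \mu\text{ is a lift of }\nu\text{ to }\Sigma\times D\}=\kappa\,s(\nu).
\end{equation}
For $d\leq4$ both sides vanish. Let $d\geq5$, and let $\xi$ be a generic point for $\nu$. Let $n(i)$ be the signed number of passages through the handles labelled $\pm e_m$ that the orbit of $\xi$ completes by time $i$. The increments $n(i+1)-n(i)$ are bounded. The number $n(i)$ differs by a bounded amount from the integral of the last component of $\omega$ along the orbit, so $n(i)/i\to s(\nu)\geq0$.

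The fiber map over $\xi$ from time $0$ to time $i$ has the form $\psi_i\circ\psi^{n(i)}\circ\psi_0^{-1}$, where the $\psi_i$ belong to the compact family of diffeomorphisms formed by the two isotopies. The numbers $n(0),\dots,n(N)$ fill an interval of length $s(\nu)N+o(N)$ with bounded gaps. Up to a change of $\varepsilon$ that does not depend on $N$, counting $(N,\varepsilon)$-separated points in the fiber is therefore the same as counting separated points for $s(\nu)N+o(N)$ iterates of $\psi$. So the fiber has Bowen entropy $\kappa s(\nu)$. Since $h_\nu(X^1)=0$, formula \eqref{LW} gives \eqref{lifts}.

\medskip\noindent
\emph{Conclusion.}
We have shown that $h_\mu(Y^1)\leq\kappa s(\mu)$ for all ergodic $\mu$. By ergodic decomposition this holds for all invariant $\mu$. Together with \eqref{hypo} and \eqref{inKhat}, it gives
\[
\rv(\mu)\in K\qquad\text{and}\qquad h_\mu(Y^1)\leq H(\rv(\mu)).
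\]
Conversely, let $w\in K$. The extreme point $\widehat w$ is the rotation vector of an ergodic measure $\nu$ of $X^1$. The lifts of $\nu$ form a compact set, so by Newhouse's theorem the supremum in \eqref{lifts} is attained. Almost every ergodic component of a maximizing lift is again a maximizing lift. Such a component has rotation vector $w$ and entropy $\kappa s(\nu)=H(w)$.
\end{proof}

\begin{remark}
If $M$ has non-zero Euler characteristic, then every vector field on $M$ has a zero. In this case Theorem \ref{thmmain} gives a complete classification: the sets of asymptotic cycles of smooth flows are exactly the compact convex subsets of $H_1(M;\bR)$ that contain $0$.
\end{remark}

Next, we pass to the torus and move the origin.

\begin{theorem}\label{thmtorus}
Let $d=d_1+d_2$ with $d_1\geq3$ and $d_2\geq0$. Let $K\subset\bR^d$ be a compact convex set containing a point $w_0$ whose first $d_1$ coordinates are rational. Let $H:K\to[0,\infty)$ be concave and upper semi-continuous, with $H\equiv0$ if $d_1\leq4$.

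Then there is a volume preserving diffeomorphism $f$ of $\bT^d$ with a lift $F$ that has rotation set $K$ and entropy function $H$. Every $w\in K$ is the rotation vector of an ergodic measure of entropy $H(w)$.
\end{theorem}

\begin{proof}
Write $w_0=(w_1,w_2)$ with $w_1\in\bQ^{d_1}$. Consider the torus
\[
M=\bR^{d_1}/(\bZ^{d_1}+\bZ w_1)
\]
and the natural projection $\pi:\bT^d\to M$. We have $H_1(M;\bR)=\bR^{d_1}$. Apply Theorem \ref{thmmain} with $k=d_2$ to the set $K-w_0$ and the function $H(w_0+\cdot)$. We obtain $Y$ and $\Xi$.

The field $\widetilde Y=(Y\circ\pi,\Xi\circ\pi)$ on $\bT^d$ is divergence free. Let $f$ be its time-one map followed by the translation by $w_0$, and let $F$ be the corresponding lift. The map $f$ preserves volume and is isotopic to the identity. Since $w_0$ lies in the kernel of $\pi$, we have $\pi\circ f=Y^1\circ\pi$, and
\[
F-\id=w_0+\Big(\int_0^1(Y,\Xi)\circ Y^t\,dt\Big)\circ\pi .
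\]
The map $f$ commutes with the translations in $\ker\pi$, so it is an isometry between the fibers of $\pi$. By \eqref{LW}, every $f$-invariant measure has the same entropy as its projection. Every ergodic measure of $Y^1$ has an ergodic lift, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $K$ contains a rational point, take $d_1=d$. If $\dim K\geq3$, then the projection of $K$ to some three coordinates has non-empty interior, and so it contains a rational point. Permute the coordinates and take $d_1=3$. In both cases, Theorem \ref{thmtorus} with $H\equiv0$ gives $\Rot_E(F)=\Rot(F)=K$. By \eqref{incl}, also $\Rot_{Pt}(F)=K$. The topological entropy is zero by the variational principle.
\end{proof}

\begin{proof}[Proof of Theorem B]
The entropy function of a diffeomorphism is concave, because $h_\mu$ and $\rv(\mu)$ are affine in $\mu$. It is upper semi-continuous by Newhouse's theorem and the compactness of the space of invariant measures. Conversely, a convex body contains a rational point, so Theorem \ref{thmtorus} applies with $d_1=d$.
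\end{proof}

\section{Pointwise rotation sets}

In dimension four and higher, the extra direction can carry the parameter of Theorem \ref{thmcore}. Orbits do not move in this direction, so different convex sets are realized side by side and are never mixed. The next theorem is Theorem C.

\begin{theorem}\label{thmstar}
Let $d\geq4$, and let $K\subset\bR^d$ be compact and star-shaped about $w_0\in\bQ^d$. Then there is a volume preserving diffeomorphism of $\bT^d$ with zero topological entropy and with a lift $F$ such that $\Rot_E(F)=\Rot_{Pt}(F)=K$.
\end{theorem}

\begin{proof}
Let $M=\bR^d/(\bZ^d+\bZ w_0)$ and $L=K-w_0$. Take $m=d$, and let $e_1,\dots,e_d$ be a basis of the lattice $\bZ^d+\bZ w_0$. Choose a continuous surjection $z\mapsto w(z)$ from a Cantor subset of $[0,1]$ onto $L$. Put $K_z=[0,w(z)]$ for $z$ in the Cantor set, and $K_z=\{0\}$ for all other $z$. These are the slices of a compact set, and each of them is contained in $L$. Let $(X_z)$ be the family given by Theorem \ref{thmcore}.

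Let $D$ and $\chi$ be as in the proof of Theorem \ref{thmmain}. Since $d\geq4$, there is a smooth function $\varphi:B^{d-3}\to[0,1]$ with $\varphi(D)=[0,1]$. Define
\[
Y(\xi,y)=\chi(y)X_{\varphi(y)}(\xi),\qquad(\xi,y)\in W\times B^{d-3}.
\]
Transport $Y$ to $M$ by Lemma \ref{lememb}, assigning to each cell its label, and extend it by zero. The result is smooth and divergence free. As before, $\eta(Y)$ and $\omega(Y)$ define cohomologous potentials.

Each slice $\Sigma\times\{y\}$ is invariant, has zero topological entropy, and has rotation set $\chi(y)K_{\varphi(y)}\subset L$. All points outside $\Sigma\times\supp\chi$ are at rest. Hence $Y^1$ has zero topological entropy. Every point of $L$ is an endpoint of $K_{\varphi(y)}$ for some $y\in D$, so $L\subset\Rot_E$.

Now consider a limit of Birkhoff averages over orbit segments whose lengths tend to infinity. If infinitely many of the segments are rest points, the limit is $0\in L$. Otherwise we may assume that the segments lie in slices $\Sigma\times\{y_j\}$ with $y_j\to y\in\supp\chi$, and that their empirical measures converge. The limit measure is invariant and is carried by $\Sigma\times\{y\}$. So the limit of the averages lies in $\chi(y)K_{\varphi(y)}\subset L$. This shows that $\Rot_{Pt}\subset L$, and by \eqref{incl} we get $\Rot_E=\Rot_{Pt}=L$.

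Finally, lift $Y^1$ to $\bT^d$ and compose it with the translation by $w_0$, as in the proof of Theorem \ref{thmtorus}. This translates both rotation sets by $w_0$ and does not change the entropy.
\end{proof}

\begin{thebibliography}{BCH}

\bibitem[Ab]{Ab} L. M. Abramov, \emph{On the entropy of a flow}, Dokl. Akad. Nauk SSSR \textbf{128} (1959).

\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970).

\bibitem[BLV]{BLV} W. Bonomo, H. Lima and P. Varandas, \emph{The rotation sets of most volume preserving homeomorphisms on $\bT^d$ are stable, convex and rational polyhedrons}, Israel J. Math. \textbf{243} (2021).

\bibitem[BCH]{BCH} P. Boyland, A. de Carvalho and T. Hall, \emph{New rotation sets in a family of torus homeomorphisms}, Invent. Math. \textbf{204} (2016).

\bibitem[FH]{FH} A. Fathi and M. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque \textbf{49} (1977).

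\bibitem[FK]{FK} B. Fayad and A. Katok, \emph{Constructions in elliptic dynamics}, Ergodic Theory Dynam. Systems \textbf{24} (2004).

\bibitem[FS]{FS} B. Fayad and M. Saprykina, \emph{Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem[Fr]{Fr} J. Franks, \emph{Realizing rotation vectors for torus homeomorphisms}, Trans. Amer. Math. Soc. \textbf{311} (1989).

\bibitem[HLT]{HLT} X. Hou, W. Lin and X. Tian, \emph{Complete realization of multifractal entropy spectra and pressure functions}, arXiv:2605.20617.

\bibitem[Je]{Je} O. Jenkinson, \emph{Rotation, entropy, and equilibrium states}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem[Kn]{Kn} H. Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. \textbf{4} (1957).

\bibitem[Ko]{Ko} A. V. Kochergin, \emph{On mixing in special flows over a shifting of segments and in smooth flows on surfaces}, Mat. Sb. \textbf{96} (1975).

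\bibitem[KQ]{KQ} T. Kucherenko and A. Quas, \emph{Flexibility of the pressure function}, Comm. Math. Phys. \textbf{395} (2022).

\bibitem[KW]{KW} T. Kucherenko and C. Wolf, \emph{Geometry and entropy of generalized rotation sets}, Israel J. Math. \textbf{199} (2014).

\bibitem[Kw1]{Kw1} J. Kwapisz, \emph{Every convex polygon with rational vertices is a rotation set}, Ergodic Theory Dynam. Systems \textbf{12} (1992).

\bibitem[Kw2]{Kw2} J. Kwapisz, \emph{A toral diffeomorphism with a nonpolygonal rotation set}, Nonlinearity \textbf{8} (1995).

\bibitem[LT]{LT} P. Le Calvez and F. A. Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. \textbf{212} (2018).

\bibitem[LW]{LW} F. Ledrappier and P. Walters, \emph{A relativised variational principle for continuous transformations}, J. London Math. Soc. \textbf{16} (1977).

\bibitem[LM]{LM} J. Llibre and R. S. MacKay, \emph{Rotation vectors and entropy for homeomorphisms of the torus isotopic to the identity}, Ergodic Theory Dynam. Systems \textbf{11} (1991).

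\bibitem[MN]{MN} B. Marcus and S. Newhouse, \emph{Measures of maximal entropy for a class of skew products}, Lecture Notes in Math. \textbf{729}, Springer, 1979.

\bibitem[MZ]{MZ} M. Misiurewicz and K. Ziemian, \emph{Rotation sets for maps of tori}, J. London Math. Soc. \textbf{40} (1989).

\bibitem[Mo]{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965).

\bibitem[N]{N} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. \textbf{129} (1989).

\bibitem[Sc]{Sc} S. Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. \textbf{66} (1957).

\bibitem[Wo]{Wo} C. Wolf, \emph{A shift map with a discontinuous entropy function}, Discrete Contin. Dyn. Syst. \textbf{40} (2020).

\bibitem[Z]{Z} K. Ziemian, \emph{Rotation sets for subshifts of finite type}, Fund. Math. \textbf{146} (1995).

\end{thebibliography}

\end{document}
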